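# The Max-Cut Semidefinite Program on Random $d$-regular Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Goemans–Williamson relaxation of the maximum cut of a random $d$-regular graph on $N$ vertices, where $d\ge3$ is fixed. We show that with high probability: (i) its value is smaller than the eigenvalue bound by $N^{3/5+o(1)}$; (ii) every optimal solution is carried by the eigenvectors whose index, counted from the spectral edge, is $N^{2/5+o(1)}$. These are the exponents predicted for the infinite-component spin glass with Gaussian couplings.

## 1. Introduction and Main Results

### 1.1. Introduction

Let $\mathcal G$ be a uniformly random simple $d$-regular graph on $N$ vertices, with adjacency matrix $A$. We fix $d\ge3$ and write $q=d-1$. The semidefinite relaxation of the maximum cut [GW] is
$$\mathrm{sdp}(\mathcal G)=\max\Big\{\sum_{\{x,y\}\text{ edge}}\frac{1-X_{xy}}2:\ X\succeq0,\ X_{xx}=1\text{ for all }x\Big\}.$$
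Its dual minimizes an extreme eigenvalue over all traceless diagonal perturbations of $A$ [DP]. The zero perturbation gives the eigenvalue bound $N(d-\lambda_{\min}(A))/4$. This equals $\mathrm{sdp}(\mathcal G)$ for vertex-transitive graphs. We ask how much the semidefinite program gains on a random graph.

To leading order it gains nothing. Montanari and Sen [MS] showed that both quantities are $N(d/4+\sqrt q/2+o(1))$. Their proof combines Friedman's theorem [F] with vectors built from waves on the infinite tree. Banks, Kleinberg and Moore [BKM] obtained a related result for the Lovász theta function. Such local constructions use balls of logarithmic radius, and they do not reach the next order. The eigenvalue bound itself is known to within $N^{1/3+o(1)}$ by the work of Huang, McKenzie and Yau [HMY1, HMY2].

A prediction for the next order comes from physics. The semidefinite program is the ground state problem for vector spins with an unlimited number of components. For Gaussian couplings on the complete graph, Hastings [Ha] and Aspelmeier and Moore [AM] predicted that the ground state condenses into about $N^{2/5}$ modes. The corresponding correction to the energy per spin is of order $N^{-2/5}$. Bethe lattice versions of this model were studied in [BA].

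We prove these exponents for random regular graphs of every fixed degree. To our knowledge, it was not previously known that the gain over the eigenvalue bound exceeds the Tracy–Widom fluctuations of that bound.

### 1.2. Statements of main results

Set $H=-A/\sqrt q$. Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_N=-d/\sqrt q$, with orthonormal eigenvectors $\psi_i$. Define
$$\Delta=2-\frac1N\max_{X\succeq0,\ X_{xx}=1}\operatorname{Tr}HX,\qquad\text{so that}\qquad \mathrm{sdp}(\mathcal G)=N\Big(\frac d4+\frac{\sqrt q}2-\frac{\sqrt q}4\Delta\Big).$$

**Theorem 1.1 (Optimal value).** Fix $d\ge3$ and $\varepsilon>0$. With probability $1-o(1)$,
$$N^{-2/5-\varepsilon}\le\Delta\le N^{-2/5+\varepsilon}.$$

The eigenvalue bound corresponds to $2-\lambda_1=O(N^{-2/3+o(1)})$ in place of $\Delta$. The semidefinite program therefore improves on it by $N^{3/5+o(1)}$ edges.

**Theorem 1.2 (Condensation).** Fix $d\ge3$ and $\varepsilon>0$. With probability $1-o(1)$, every optimal $X$ satisfies
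$$\frac1N\sum_{N^{2/5-\varepsilon}\le i\le N^{2/5+\varepsilon}}\langle\psi_i,X\psi_i\rangle=1-o(1).$$

We do not identify a leading constant for $\Delta$. Theorem 1.2 locates the mass of $X$ and does not determine its exact rank.

### 1.3. Comments on key ideas

The exponent has a simple heuristic explanation. Spreading $X$ over $k$ modes costs $(k/N)^{2/3}$. The diagonal then fluctuates by $k^{-1/2}$, and repairing it costs $1/k$. These costs balance at $k=N^{2/5}$.

The difficulty is to show that no choice of $X$ avoids the second cost. We construct a diagonal matrix $D$ from the long closed non-backtracking walks at each vertex. We then prove that near the edge $D$ acts like a negative multiple of the resolvent, in operator norm. It therefore lowers all the edge eigenvalues at once.

Since $D$ depends on the graph, this requires a high moment estimate. We use the local resampling of [BKY, BHY], with an isolation condition like that of Huang and Yau [HY, Section 3]. We combine it with an expansion modeled on fluctuation averaging [EKY]. Short walks obstruct the expansion, because they make some Green's function entries large. We remove them by a high order finite difference in the spectral parameter. The removed part has a harmless operator norm.

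### 1.4. Some notations

Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on all fixed parameters. An event has *overwhelming probability* if it fails with probability $O(N^{-\mathfrak C})$ for every $\mathfrak C$. We write $Y\prec Y'$ if, for each $\varepsilon>0$, we have $|Y|\le N^\varepsilon Y'$ with overwhelming probability. All random variables that we integrate are polynomially bounded, so we discard such exceptional events without further comment.

## 2. Tree-like Graphs

**Definition 2.1 (Choices of parameters).** Fix $0<\delta\le1/100$ and set
$$w_0=N^{-1/5-\delta},\quad\theta=(Nw_0)^{-1/2},\quad\vartheta=N^{\delta/40}\theta,\quad h=N^{-\delta/10},\quad\mu=N^{9\delta/4},$$
$$\ell=\Big\lfloor\frac\delta{1200}\log_qN\Big\rfloor,\qquad L=5\ell,\qquad r=\lfloor\log_q\theta^{-2}\rfloor .$$
Fix an even integer $p\ge16/\delta$. Put $m=\lceil10(2p+1)/\delta\rceil$ and
$$\mathsf W=\{w_0,2w_0,3w_0\}\cup\{w_0+ih:1\le i\le m\}.$$

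These choices give
$$q^{-r/2}\asymp\theta,\quad q^r\le N^{4/5},\quad q^{6L}\theta\le\vartheta,\quad h^m\le N^{-2p-1},\quad \mu Nw_0^3\theta=\mu N^2w_0^4\theta^3=N^{-\delta/4}.\tag{2.1}$$

### 2.1. Pairings and short walks

Attach $d$ half-edges to each vertex, and view a graph as a perfect matching $J$ of the $dN$ half-edges. Let $\mathcal T$ be the set of matchings whose graph is simple and has at most one cycle in every ball of radius $\ell$.

A uniform matching is simple with probability bounded below. Given that it is simple, it lies in $\mathcal T$ with probability $1-o(1)$ [HY, Proposition 2.1]. **From now on $\mathcal G$ is uniform on $\mathcal T$.** All walks below are non-backtracking. Let $\varrho(y)$ be the least length of a nontrivial walk from $y$ to $y$.

**Lemma 2.2.** Let $q^j\le N^{5/6}$.

1. The number of walks of length $j$ between any two vertices is $\prec1$.
2. $\#\{y:\varrho(y)\le j\}\prec q^j$.
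3. For each $\mathfrak C$, with probability $1-O(N^{-\mathfrak C})$, all balls of radius $\frac18\log_qN$ have cycle rank $O_{\mathfrak C}(1)$.

*Proof.* Part 3 is [HY, Proposition 2.1]. For the other parts we may use an unconditioned uniform matching.

An *ear* of a subgraph $F$ is a walk that starts in $F$, uses no edge of $F$, and stops on first hitting $F$ or itself. Condition on the presence of a subgraph $F$ of size $O(\log N)$. Exposing a walk edge by edge shows that the expected number of ears of length at most $j$ is $O(q^j\log^2N/N)$.

For part 1, start with $F=\{x,y\}$. As long as some walk of length $j$ from $x$ to $y$ is not contained in $F$, add an ear taken from it. The probability that this continues for $n$ steps for some $x,y$ is at most $N^{2-n/6+o(1)}$. So, for a large fixed $n$, we may assume that all these walks lie in a subgraph of size $O(\log N)$. On $\mathcal T$, there are $O(1)$ walks with given endpoints and a given length at most $\ell$. Cutting a walk into $O(1)$ such pieces gives the bound $(\log N)^{O(1)}$.

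For part 2, sample $n$ independent uniform vertices in turn. If all have $\varrho\le j$, each one either lies in the subgraph built so far, or can be added to it together with an ear. This has probability $O(q^j\log^2N/N)^n$. Markov's inequality finishes the proof. ∎

### 2.2. Spectral estimates

We use two known results.

**Theorem 2.3 ([HY, Theorems 1.2, 1.4 and 4.2]).** There is $c_0=c_0(d,\delta)>0$ such that the following hold with overwhelming probability.

1. $|\lambda_i|\le2+o(1)$ for $i<N$, and $\|\psi_i\|_\infty\le(\log N)^{O(1)}N^{-1/2}$ for all $i$.
2. Let $\zeta\in[2,d]+\mathrm iN^{-1/2}$, and suppose that the radius-$\ell$ neighborhood of $\{x,y\}$ is a forest. Then $(\zeta-H)^{-1}_{xy}$ is within $N^{-c_0}$ of the same entry for the infinite $d$-regular forest extending this neighborhood.

Here we take $\mathfrak c=\delta/300$ in [HY]. The tree-like set of that paper also limits the number of vertices near short cycles. That condition holds with overwhelming probability by [HY, Proposition 2.1].

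**Theorem 2.4 ([HMY1]).** Let $\gamma_i$ be the decreasing $N$-quantiles of the Kesten–McKay law on $[-2,2]$. For every $\varepsilon>0$, with probability $1-o(1)$,
$$|\lambda_i-\gamma_i|\le N^{-2/3+\varepsilon}\min(i,N-i)^{-1/3}\qquad(1\le i<N).$$

For $w>0$ put
$$u=-\frac{e^{-w}}{\sqrt q},\qquad\kappa=e^w(1-u^2),\qquad R=R(w)=(2\cosh w-H)^{-1},\qquad\mathcal E=\frac\kappa N\operatorname{Tr}R-1 .$$
The Kesten–McKay integral of $(2\cosh w-\lambda)^{-1}$ is $1/\kappa$, and $2-\gamma_i\asymp(i/N)^{2/3}$. So Theorem 2.4 gives, with probability $1-o(1)$ and for all $w\in\mathsf W$,
$$R\succ0,\qquad\|R\|\lesssim w^{-2},\qquad\operatorname{Tr}R^2\asymp N/w,\qquad\operatorname{Tr}R^3\asymp N/w^3,\qquad|\mathcal E|\le N^{\delta-1}w^{-2}.\tag{2.2}$$

### 2.3. The non-backtracking Green's function

We regard $J$ as a symmetric permutation matrix on half-edges. Let $\iota$ be the $dN\times N$ incidence matrix between half-edges and vertices, and let $C=\iota\iota^{\top}-I$. Then $A=\iota^\top J\iota$.

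The entry $(a,b)$ of $P_j=(CJ)^jC$ counts the walks of length $j$ that may be entered through $a$ and left through $b$. Define the symmetric matrices
$$Z=Z(w)=(C^{-1}-uJ)^{-1},\qquad M=(I+uJ)^{-1}.$$
As a formal series, $Z=\sum_ju^jP_j$. The following forms of the Ihara–Bass identity [Ba] are verified in the appendix:
$$Z=-M+\kappa M\iota R\iota^\top M,\qquad Z\mathbf 1=\frac q{1-qu}\mathbf 1,\tag{2.3}$$
$$\iota^\top JM\iota=\frac{I-(\kappa R)^{-1}}u,\qquad\iota^\top M^2\iota=\frac{(d-2)I+2(\kappa R)^{-1}}{1-u^2},\tag{2.4}$$
$$\kappa R_{xx}=1+u^2\sum_{a,b\text{ at }x}Z(Ja,Jb),\tag{2.5}$$
$$\operatorname{Tr}Z=\frac{(d-2)N\mathcal E}{1-u^2},\qquad\sum_x\sum_{a\ne b\text{ at }x}Z(Ja,Jb)=\frac{(1-e^{-2w})N\mathcal E}{u^2(1-u^2)}.\tag{2.6}$$
Moreover, $Z$ exists if and only if $R$ does.

**Definition 2.5.** Let $\Omega_K\subset\mathcal T$ be the set of graphs with $\lambda_1<2\cosh w_0$ and
$$|\operatorname{Tr}Z(w)|\le KN\theta,\qquad\operatorname{Tr}Z(w)^2\le K(N\theta)^2\qquad(w\in\mathsf W).$$

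By (2.2), $\mathbb P(\Omega_{K_0})=1-o(1)$ for some constant $K_0$. The singular values of $M\iota$ are of order one. Hence on $\Omega_K$ we have $\operatorname{Tr}R\lesssim N$ and $\operatorname{Tr}R^2\lesssim(N\theta)^2$. Delocalization then gives, on $\Omega_K$,
$$|Z(a,b)|\prec1,\qquad(R^2)_{xx}\prec N\theta^2,\qquad\sum_bZ(a,b)^2\prec N\theta^2.\tag{2.7}$$

The middle bound holds for all $w\ge w_0$ by monotonicity. Removing the imaginary part of $\zeta$ in Theorem 2.3 therefore costs $\prec N^{1/2}\theta^2\le N^{-1/4}$. After decreasing $c_0$, we obtain on $\Omega_K$
$$Z(a,b)=Z^{\rm forest}(a,b)+O(N^{-c_0}).\tag{2.8}$$
This holds whenever $w\ge w_0$, $2\cosh w\le d$, and the radius-$\ell$ neighborhood of the edges containing $a,b$ is a forest. Here $Z^{\rm forest}=\sum_ju^jP_j$ is computed in that forest.

## 3. Local Resampling

A *site* $i$ consists of a vertex $x_i$, distinct half-edges $a_{i1},\dots,a_{ik}$ at $x_i$, and half-edges $c_{i1},\dots,c_{ik}$. The $c_{ij}$ are always uniform and independent of everything else. The number of sites is always bounded.

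Let $E_i$ be the set of edges containing some $a_{ij}$ or $c_{ij}$. Let $\Sigma_i$ be the set of their half-edges and $V_i$ the set of their endpoints. *Switching* site $i$ means making, for every $j$, the replacement
$$\{a_{ij},Ja_{ij}\},\ \{c_{ij},Jc_{ij}\}\quad\longrightarrow\quad\{a_{ij},c_{ij}\},\ \{Ja_{ij},Jc_{ij}\},$$
and replacing the datum $c_{ij}$ by the old partner $Ja_{ij}$.

For $i\ne j$, let $\rho_{ij}=\operatorname{dist}(V_i,V_j)$. Put $\rho_{ii}=0$ if $|V_i|<3k+1$. Otherwise let $\rho_{ii}$ be the least length of a nontrivial walk from $V_i$ to $V_i$ avoiding $E_i$. Set $\rho_i=\min_j\rho_{ij}$.

Site $i$ is *free* if $\rho_i>L$. A set $S$ of sites is *admissible* if $\rho_{ij}>L$ for all $i,j\in S$. In that case $\mathcal G_S$ is the graph with all sites of $S$ switched, and $Z^S$ is its Green's function.

**Lemma 3.1.** Fix a set $\mathsf R$ of indices, and let $U$ be the set of free sites in $\mathsf R$. Switching $U$ is an involution on the pairs (graph in $\mathcal T$, data $c$), and it preserves the set of free sites. In particular it preserves the uniform measure.

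*Proof.* Switching a free site preserves $V_i$ and all edges outside $E_i$. No walk of length at most $L$ from another site reaches $V_i$. Hence none of the conditions $\rho_{jk}\le L$ changes, and switching again undoes the operation.

The radius-$2\ell$ neighborhood of $V_i$ is a forest before and after the switching. A radius-$\ell$ ball containing a new edge lies in such a forest. Every other radius-$\ell$ ball is a subgraph of the corresponding old ball. Thus the new graph is in $\mathcal T$. ∎

Apply the lemma with only the sites of $S$ present. On the event that $S$ is admissible, the law of $\mathcal G_S$ is then dominated by the uniform law. So statements of overwhelming probability hold simultaneously for all the graphs $\mathcal G_S$.

**Lemma 3.2 (Stability).** With overwhelming probability the following holds. If $S$ is admissible and $\mathcal G_{S'}\in\Omega_K$ for one $S'\subset S$, then $\mathcal G_{S'}\in\Omega_{K+1}$ for every $S'\subset S$.

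*Proof.* It suffices to show that switching one site increases $K$ by $o(1)$. Let $V=u(J'-J)$, which is supported on $\Sigma=\Sigma_i$.

By (2.8), $Z|_\Sigma=C|_\Sigma+o(1)$. The matrix $C|_\Sigma$ is supported on the block of the $a_{ij}$, and $V$ vanishes on that block. So $(C|_\Sigma V)^2=0$, and $I-Z|_\Sigma V$ has a bounded inverse. Consequently the new Green's function exists and equals
$$Z'=Z+ZV(I-Z|_\Sigma V)^{-1}Z .$$
This holds for all $w\ge w_0$ with $2\cosh w\le d$. The new graph therefore has $\lambda_1<2\cosh w_0$. By (2.7), the trace norm of $Z'-Z$ is $\prec N\theta^2=o(N\theta)$, which controls both traces in Definition 2.5. ∎

The *seeds* of site $i$ are $x_i$ and the vertices of the $c_{ij}$. The vertex $x_i$ is either fixed or sampled uniformly and independently. We also allow a bounded number of further fixed seeds. For $w\in\mathsf W$ define
$$k_0(y)=q^{-\varrho(y)/2}+\mathbf 1(\varrho(y)\le L+2),$$
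$$k(y,y')=q^{-\operatorname{dist}(y,y')/2}+\mathbf 1(\operatorname{dist}(y,y')\le L+2)+\max_{a,b}|Z(a,b)|.$$
In the maximum, $a$ and $b$ range over half-edges at vertices within distance one of $y$ and $y'$, respectively. Put
$$\Gamma_i=\sum_y\Big(k_0(y)+\sum_{y'}k(y,y')\Big),$$
where $y$ ranges over the random seeds of site $i$, and $y'$ over all other entries in the list of all seeds.

Every vertex of $V_i$ is within distance one of a seed. Thus, when $x_i$ is random,
$$q^{-\rho_i/2}+\mathbf 1(\rho_i\le L)\lesssim\Gamma_i.\tag{3.1}$$

**Lemma 3.3.** On $\Omega_K$, for any set $S$ of sites,
$$\mathbb E\Big[\prod_{i\in S}\Gamma_i\ \Big|\ \mathcal G,\text{ the data of the sites outside }S\Big]\prec\theta^{|S|}.$$
This remains true if we add to $k_0$ any nonnegative function whose average is $\prec\theta$.

*Proof.* By Lemma 2.2, the average of $k_0$ is $\prec(q^{r/2}+q^L)/N+\theta\lesssim\theta$. By (2.7), $N^{-1}\sum_{y'}k(y,y')^2\prec\theta^2$ for every $y$.

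Expand the product. Each term selects $|S|$ distinct random seeds. Each selected seed $y$ carries a factor $k_0(y)$ or $k(y,y')$; in the second case draw an arrow from $y$ to $y'$.

Successively average over selected seeds with no incoming arrow, gaining $\theta$ each time. What remains is a union of disjoint cycles. A cycle of length $n\ge2$ contributes $\operatorname{Tr}(k/N)^n\le\|k/N\|_{\rm HS}^n\prec\theta^n$. ∎

## 4. The Optimal Value and Condensation

### 4.1. Two key propositions

Write $Z^\sharp=Z-\sum_{j<r}u^jP_j$ for the contribution of long walks.

**Proposition 4.1.** For every $K$ and $w\in\mathsf W$, we have $\max_{a,b}|Z^\sharp(a,b)|\prec\vartheta$ on $\Omega_K$.

Define
$$\widehat Z=\sum_{i=0}^m(-1)^i\binom miZ(w_0+ih)-\frac\alpha{dN}\mathbf 1\mathbf 1^\top,$$
where $\alpha$ is chosen so that $\widehat Z\mathbf 1=0$. By (2.3), $\alpha$ is deterministic and $O(h^m)$.

The $m$-th difference of $e^{-jw}$ with step $h$ is at most $(jh)^m$. Hence Lemma 2.2 and Proposition 4.1 imply
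$$\max_{a,b}|\widehat Z(a,b)|\prec\vartheta\quad\text{on }\Omega_K.\tag{4.1}$$

For the rest of this section $u,\kappa,M,R$ are taken at $w_0$ unless indicated, and $z=2\cosh w_0$. Set
$$\tau=\frac{d\kappa\mu Nw_0^4}{2(d-2)^2},\qquad\beta=\frac{2q\tau}{dN}.$$
Define a diagonal matrix $D$ on vertices and a matrix $W$ on half-edges by
$$D_{xx}=-\tau\sum_{a\ne b\text{ at }x}\widehat Z(Ja,Jb),\qquad W=J\iota D\iota^\top J+\beta\widehat Z.$$

**Proposition 4.2.** With probability $1-o(1)$, $|\operatorname{Tr}(\widehat ZW)^p|\le N^{-\delta p/8}$.

We prove these propositions in Sections 5 and 6.

### 4.2. The dual certificate

**Proposition 4.3.** With probability $1-o(1)$, we have $|\operatorname{Tr}D|\le Nw_0^2$ and
$$z-H-D\succeq\tfrac12(z-H)+\mu w_0^4R.\tag{4.2}$$

*Proof.* By (2.2) and (2.6), $|\operatorname{Tr}D|\lesssim\tau N^\delta/w_0=o(Nw_0^2)$.

By (2.3), we can write $\widehat Z=FF^\top+B$, where
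$$F=\sqrt\kappa\,M\iota R^{1/2},\qquad\|F\|\lesssim w_0^{-1},\qquad\|B\|\lesssim h^{-2}.$$
By (4.1) and (2.1), $\|W\|\prec\tau\vartheta+\beta w_0^{-2}\lesssim N^{-\delta/8}w_0h$. Put $\eta=\|W\|/(w_0h)$ and $\mathcal K=F^\top WF$.

Expand $\operatorname{Tr}((FF^\top+B)W)^p$. The term without $B$ is $\operatorname{Tr}\mathcal K^p=\|\mathcal K\|_p^p$, where $\|\cdot\|_p$ is the Schatten norm. The term without $F$ is $O(N\eta^p)$. Every other term is the trace of a product of copies of $\mathcal K$ and at least one block $F^\top W(BW)^iF$ with $i\ge1$. Since $w_0\le h$, such a block has norm $O(\eta^{i+1})$. Hölder's inequality gives
$$\|\mathcal K\|_p^p\le|\operatorname{Tr}(\widehat ZW)^p|+O\Big(\sum_{j=1}^p\|\mathcal K\|_p^{p-j}(N^{1/p}\eta)^j\Big).$$
By Proposition 4.2, $\|\mathcal K\|\lesssim N^{-\delta/8}+N^{1/p}\eta=o(1)$.

By (2.4), with errors in operator norm,
$$\iota^\top JF=\sqrt\kappa\,u^{-1}R^{1/2}+O(1),\qquad F^\top F=(d-2)e^{w_0}R+O(1).$$
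Substituting these and the value of $\beta$, we find
$$\mathcal K=\frac\kappa{u^2}R^{1/2}(D+\mu w_0^4R)R^{1/2}+O\Big(\frac{\|D\|}{w_0}+\frac\beta{w_0^2h^2}\Big).$$
The error is $o(1)$. Hence $D+\mu w_0^4R\preceq\frac12R^{-1}$, which is (4.2). ∎

### 4.3. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* For an optimal $X$, Proposition 4.3 gives
$$\frac1N\operatorname{Tr}\Big[\Big(\tfrac12(z-H)+\mu w_0^4R\Big)X\Big]\le z-2+\Delta-\frac{\operatorname{Tr}D}N\le\Delta+3w_0^2.\tag{4.3}$$
By the arithmetic–geometric mean inequality, the left side is at least $\sqrt{2\mu}\,w_0^2$. Thus $\Delta\ge w_0^2=N^{-2/5-2\delta}$.

For the upper bound, let $Y\succ0$ be the multiple of $R(w_0)R(2w_0)R(3w_0)$ with trace $N$. By (2.2), the multiplier is of order $w_0^3$, and $\operatorname{Tr}(z-H)Y\lesssim Nw_0^2$. By partial fractions, $Y$ is a linear combination of the three resolvents with coefficients $O(1/w_0)$.

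For each of the three resolvents, (2.5), Lemma 2.2 and Proposition 4.1 give $|\kappa R_{xx}-1|\prec\vartheta+q^{-\varrho(x)/2}$. The diagonal of $Y$ has average one, so Lemma 2.2 yields
$$\frac1N\sum_x(Y_{xx}-1)^2\prec\frac{\vartheta^2}{w_0^2}.$$

Rescale each row of $Y^{1/2}$ to unit length, and call the result $Y^{1/2}+\Xi$. Then $\|\Xi\|_{\rm HS}^2\le\sum_x(Y_{xx}-1)^2$. The Gram matrix $X'$ of these rows is feasible. Since $z-H\succ0$,
$$N\Delta\le\operatorname{Tr}(z-H)X'\le2\operatorname{Tr}(z-H)Y+2\|z-H\|\,\|\Xi\|_{\rm HS}^2\le N^{3/5+4\delta}.$$
As $\delta$ is arbitrary, the theorem follows. ∎

*Proof of Theorem 1.2.* By Theorem 1.1, the right side of (4.3) is $O(N^{-2/5+\delta/8})$. Theorem 2.4 gives
$$\frac{\mu w_0^4}{z-\lambda_i}\gtrsim\mu w_0^2=N^{-2/5+\delta/4}\quad\text{for }i\le N^{2/5-3\delta},$$
$$z-\lambda_i\gtrsim N^{-2/5+2\delta/3}\quad\text{for }i\ge N^{2/5+\delta}.$$
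By (4.3), these two ranges together carry a fraction $O(N^{-\delta/8})$ of $\operatorname{Tr}X=N$. Take $\delta\le\varepsilon/3$. ∎

## 5. Proof of Proposition 4.1: Entrywise Estimates

Fix $w\in\mathsf W$. We use the recursions
$$Z=C+uCJZ=C+uCJC+u^2CJZJC.\tag{5.1}$$

### 5.1. Closed walks

Let $\sigma(a)=|Z(a,a)|+|Z(a,Ja)|$, and let $\bar\sigma$ be its average over half-edges.

**Lemma 5.1.** For every $K$, we have $\bar\sigma\prec\theta$ on $\Omega_K$.

*Proof.* Let $\xi_x=\sum_{a\ne b\text{ at }x}|Z(Ja,Jb)|$, with average $\bar\xi$. We first show that on $\Omega_K$,
$$\bar\sigma\prec\theta+\bar\xi.\tag{5.2}$$

Let $a$ be at $x$. By (5.1), $|Z(a,Ja)|\le\xi_x$, and $\phi(a)=Z(a,a)$ satisfies
$$\phi(a)=e^{-2w}(\mathcal P\phi)(a)+O(\xi_x),\qquad\mathcal P=CJ/q.$$
The matrix $\mathcal P$ is doubly stochastic.

By (2.3) and Theorem 2.3, the restriction of $(C^{-1}-uJ)^{-1}$ to $\mathbf 1^\perp$ is analytic and bounded for complex $|u|\le q^{-3/4}$. Cauchy's estimate gives $\|\mathcal P^j|_{\mathbf 1^\perp}\|\lesssim q^{-j/4}$.

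Iterate the recursion for $\phi$ a large constant times $\log N$. The average of $|\phi|$ is then at most $|\operatorname{Tr}Z|/(dN)+O(\bar\xi\log N+N^{-1})$. This proves (5.2).

Now suppose that $\bar\sigma\prec\sigma_0$ on $\Omega_{K+1}$, for a deterministic $\sigma_0\ge\theta$. Take $n$ sites with independent uniform vertices, each using all $d$ half-edges. Let $U$ be the set of free sites. By Lemma 3.1,
$$\mathbb E[\mathbf 1_{\Omega_K}\bar\xi^{\,n}]=\mathbb E\Big[\mathbf 1_{\Omega_K}(\mathcal G_U)\prod_i\xi_{x_i}(\mathcal G_U)\Big].$$
By Lemma 3.2, we may assume on the right that $\mathcal G\in\Omega_{K+1}$.

If $i\notin U$, then $\xi_{x_i}(\mathcal G_U)\prec1\lesssim\Gamma_i$ by (3.1). If $i\in U$, the new partners of the half-edges at $x_i$ are the $c_{ij}$. We have $Z^U=Z+Z(V+VZ^UV)Z$, where $V=u(J_U-J)$ and $J_U$ is the switched matching. Using (2.7), we obtain in both cases
$$\xi_{x_i}(\mathcal G_U)\prec\Gamma_i+\sum_{j\ne j'}\sigma(c_{ij})\sigma(c_{ij'}).$$

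Expand the product over $i$. Apply Lemma 3.3 to the sites that contribute $\Gamma_i$, and then average over the remaining independent half-edges. We get $\mathbb E[\mathbf 1_{\Omega_K}\bar\xi^{\,n}]\prec(\theta+\sigma_0^2)^n$.

Since $n$ is arbitrary, Markov's inequality and (5.2) give $\bar\sigma\prec\theta+\sigma_0^2$ on $\Omega_K$. By (2.7), (2.8) and Lemma 2.2, we may start from a negative power $\sigma_0=N^{-c}$, for every $K$. Finitely many iterations prove the lemma. ∎

### 5.2. Large entries do not cluster

Put $s=4L$ and $\lambda=N^\varepsilon q^s\theta$, with $\varepsilon>0$ fixed. Let $b_1,\dots,b_n$ be half-edges at vertices $x_1,\dots,x_n$. We call them *separated around* a vertex $o$ if:

- the $x_i$ are at mutual distances greater than $L+2$, and $\varrho(x_i)>L+2$;
- each $x_i$ is joined to $o$ by a path of length at most $s$ that avoids all the edges $\{b_j,Jb_j\}$.

**Lemma 5.2.** Given $K$ and $\mathfrak C$, there is $n$ such that the following event has probability $O(N^{-\mathfrak C})$: $\mathcal G\in\Omega_K$, and there are a vertex $o$, a half-edge $f$, and $b_1,\dots,b_n$ separated around $o$, with $|Z^\sharp(Jb_i,f)|>\lambda$ for every $i$.

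*Proof.* Fix $o,f,b_1,\dots,b_n$. Use the sites $(x_i,b_i,c_i)$, each with one marked half-edge, and add the vertex of $f$ as a fixed seed.

Given a graph in the event, with conditional probability at least $1/2$ all sites are free and the edges of the $c_i$ miss the paths from $o$ to the $x_i$. These paths then survive the switching. Let $U=\{1,\dots,n\}$. By Lemma 3.1, the probability for this tuple is at most twice the probability that
$$U\text{ is admissible},\quad\mathcal G_U\in\Omega_K,\quad\operatorname{dist}_{\mathcal G}(o,x_i)\le s,\quad|(Z^U)^\sharp(c_i,f)|>\lambda\quad\text{for all }i.$$
By Lemma 3.2, we may assume $\mathcal G\in\Omega_{K+1}$.

The identity $Z^U=Z+ZVZ^U$ gives $|Z^U(c_i,f)|\prec\Gamma_i+\sigma(c_i)$. A walk in $\mathcal G_U$ entered through $c_i$ is a walk in $\mathcal G$ until it next meets a site. So the short walks from $c_i$ to $f$ contribute $\prec\Gamma_i$, by Lemma 2.2.

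Lemmas 3.3 and 5.1 now bound the conditional probability given $\mathcal G$ by $N^{o(1)}(\theta/\lambda)^n$. For given $\mathcal G$ and $o$, only $O(q^{sn})$ tuples satisfy the distance condition. Summing over these tuples and over $o,f$ gives $N^{2-\varepsilon n+o(1)}$. ∎

### 5.3. Proof of Proposition 4.1

Let $\Lambda=\max_{a,b}|Z^\sharp(a,b)|$. From $Z^\sharp=(uCJ)^rZ$ we get
$$Z^\sharp(a,f)=\sum_{r\le j<r+s}u^jP_j(a,f)+u^s\sum_b(CJ)^s(a,Jb)\,Z^\sharp(Jb,f).\tag{5.3}$$
By Lemma 2.2, the first sum is $\prec\theta$. The coefficients $(CJ)^s(a,Jb)$ are each $\prec1$, and they add up to $q^s$.

Let $o$ be the vertex of $a$. In the ball of radius $s+L+2$ around $o$, repeatedly delete vertices of degree one other than $o$. By Lemma 2.2(3), the remaining core has $O(s)$ vertices. Thus $O(sq^L)$ half-edges lie within distance $L+2$ of the core.

Every other $b$ contributing to (5.3) lies in a pendant tree and points away from $o$. Its vertex has $\varrho>L+2$. A family of such half-edges is separated around $o$ if their vertices have a common distance from $o$ and mutual distances greater than $L+2$. By Lemma 5.2, at most $O(sq^L)$ of them satisfy $|Z^\sharp(Jb,f)|>\lambda$.

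Taking the maximum in (5.3), we conclude that
$$\Lambda\prec\theta+q^{s/2}\lambda+q^{L-s/2}\Lambda\lesssim N^\varepsilon q^{6L}\theta+q^{-L}\Lambda.$$
The factor $q^{-L}$ is of the order of a fixed negative power of $N$, so the last term can be absorbed. Since $\varepsilon$ is arbitrary, (2.1) gives $\Lambda\prec\vartheta$. ∎

## 6. Proof of Proposition 4.2: Fluctuation Averaging

Choose a smooth compactly supported $\chi:\mathbb R\to[0,1]$ that equals one on $[-K_0,K_0]$. Define
$$\omega(\mathcal G)=\mathbf 1(\lambda_1<2\cosh w_0)\prod_{w\in\mathsf W}\chi\Big(\frac{\operatorname{Tr}Z(w)}{N\theta}\Big)\chi\Big(\frac{\operatorname{Tr}Z(w)^2}{(N\theta)^2}\Big).$$
Then $\omega=1$ with probability $1-o(1)$, and $\omega$ is supported in some $\Omega_K$. Products containing $\omega$ are set to zero outside its support. We will prove
$$\mathbb E\big[\omega\,(\operatorname{Tr}(\widehat ZW)^p)^2\big]\prec(N\tau\vartheta^3)^{2p}.\tag{6.1}$$
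By (2.1), $N\tau\vartheta^3\asymp N^{-7\delta/40}$. So (6.1) and Markov's inequality imply Proposition 4.2.

We use $2p$ sites with independent uniform vertices, each using all $d$ half-edges. Put
$$g_i=\vartheta+q^{-\rho_i/2}.$$
Let $\nabla_i$ be the change in a function of the graph when site $i$ is switched. Any half-edges appearing as arguments are held fixed. Write $\nabla_S=\prod_{i\in S}\nabla_i$.

### 6.1. Mixed differences

**Lemma 6.1.** Let $S$ be admissible, and suppose that $\omega(\mathcal G_{S'})\ne0$ for some $S'\subset S$. Let each of $e,f$ be either some $c_{jl}$, or some $Ja_{jl}$ with $j\notin S$. Then, for $T\subset S$ and any choice of switched sites in $S\setminus T$,
$$|\nabla_T\widehat Z(e,f)|\prec\vartheta\prod_{i\in T}g_i,\qquad|\nabla_T\,\omega|\prec\prod_{i\in T}g_i.$$

*Proof.* By Lemma 3.2, all graphs involved lie in $\Omega_{K+1}$. Hence (2.7) and Proposition 4.1 apply to them, and the indicator in $\omega$ equals one. For $T=\emptyset$ the claim follows from (4.1).

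Let $n=|T|\ge1$. By the resolvent identity and the discrete product rule, $\nabla_TZ(e,f)$ is a sum of $O(1)$ terms
$$\pm u^nZ^{S_0}(e,b_1)\,Z^{S_1}(b_1',b_2)\cdots Z^{S_n}(b_n',f).\tag{6.2}$$
Here $S_k\subset S$ and $b_k,b_k'\in\Sigma_{i_k}$, where $i_1,\dots,i_n$ is an ordering of $T$. The list of terms does not depend on $w$.

We claim that a factor adjacent to site $i\in T$ counts no walk shorter than $\rho_i$. If the factor joins site $i$ to another site, each of its walks contains a path of $\mathcal G$ from $V_i$ to some $V_j$ with $j\ne i$. Otherwise it is an end factor whose outer argument is some $c_{il}$. Its walks then start along an edge outside $E_i$ and must reach a site again. This proves the claim.

Split each factor into its short part and its $\sharp$ part. For a factor adjacent to $i$, both parts are $\prec g_i$.

If a product contains a $\sharp$ part, bound that part by $\vartheta$. Assign to each site the adjacent factor on the side away from this part. The assigned factors are distinct, so the product is $\prec\vartheta\prod_{i\in T}g_i$.

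The product of all the short parts is a polynomial in $e^{-w}$ of degree $O(\log N)$, with coefficients $\prec1$. Its $m$-th difference is $\prec h^m\le\vartheta^{n+1}$. This proves the first estimate.

For $\nabla_T\operatorname{Tr}Z$, sum (6.2) over $e=f$. By (2.7), the two end factors together contribute $\prec N\theta^2$. The interior factors give $g_i$ for all sites but one. Since $\theta\le g_i$,
$$|\nabla_T\operatorname{Tr}Z|\prec N\theta\prod_{i\in T}g_i .$$

For $\operatorname{Tr}Z^2$, the product rule divides $T$ between two strings of the form (6.2). If both strings contain a site, the two junctions contribute $(N\theta^2)^2$, and the interior factors cover all sites but two. If one string contains no site, the junction is an entry of a product of three Green's functions. Their operator norms are $O(N\theta)$, so this entry is $\prec N\theta\cdot N\theta^2$. The interior factors then cover all sites but one. In both cases,
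$$|\nabla_T\operatorname{Tr}Z^2|\prec(N\theta)^2\prod_{i\in T}g_i.$$

Finally, interpolate the arguments of $\chi$ multilinearly on $[0,1]^T$. Then $\nabla_T\omega$ is the integral of a mixed derivative, and the chain rule gives the second estimate. ∎

### 6.2. The cancellation

For a $d$-tuple $e=(e_1,\dots,e_d)$ of half-edges, let $\mathbf e_j$ be the coordinate vector of $e_j$, and define
$$W_0(e)=-\Big(\sum_{j\ne j'}\widehat Z(e_j,e_{j'})\Big)\sum_{l,l'}\mathbf e_l\mathbf e_{l'}^\top,\qquad W_1(e)=2dq\,\widehat Z(e_1,e_2)\,\mathbf e_1\mathbf e_2^\top.$$
Write $Ja_i$ and $c_i$ for the tuples of site $i$. By the choice of $\beta$,
$$W=N\tau\big(\mathbb E_{x_i}W_0(Ja_i)+\mathbb E_{c_i}W_1(c_i)\big).\tag{6.3}$$

The rows of $\widehat Z$ sum to zero. So in $\mathbb E_{c_i}W_0(c_i)$, only the $2dq$ terms with $\{l,l'\}=\{j,j'\}$ survive. Hence, for every fixed graph,
$$\mathbb E_{c_i}\big[W_0(c_i)+W_1(c_i)\big]=0.\tag{6.4}$$

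### 6.3. Proof of (6.1)

For $\mathsf R\subset\{1,\dots,2p\}$, let $t_i=0$ if $i\in\mathsf R$, and $t_i=1$ otherwise. For a second set $\mathsf B$ of sites, let $e_i=Ja_i$ if $i\in\mathsf R\cap\mathsf B$, and $e_i=c_i$ otherwise. Here $J$ is the matching of $\mathcal G$.

With these half-edges fixed, define a function of the graph by
$$\Phi_{\mathsf R,\mathsf B}=\omega\cdot\operatorname{Tr}\prod_{i=1}^p\widehat ZW_{t_i}(e_i)\cdot\operatorname{Tr}\prod_{i=p+1}^{2p}\widehat ZW_{t_i}(e_i).$$
It is $\omega$ times a sum of $O(1)$ products of $4p$ entries of $\widehat Z$.

Let $\mathcal V$ be the random set of unordered pairs $\{i,j\}$ with $\rho_{ij}\le L$, where $i=j$ is allowed. For a set $\mathcal A$ of pairs, let $[\mathcal A]$ be the set of sites occurring in it. The free sites of $\mathsf R$ are $U=\mathsf R\setminus[\mathcal V]$.

Insert (6.3) for each factor $W$ and apply Lemma 3.1. The left side of (6.1), divided by $(N\tau)^{2p}$, becomes
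$$\sum_{\mathsf R}\mathbb E\,\Phi_{\mathsf R,[\mathcal V]}(\mathcal G_U)=\sum_S\sum_{\mathsf R\supset S}\mathbb E\Big[\mathbf 1(S\text{ admissible})\,\mathbf 1(S\cap[\mathcal V]=\emptyset)\,\nabla_S\Phi_{\mathsf R,[\mathcal V]}\Big].$$

For any function $\Psi$ of a set of pairs, inclusion–exclusion gives
$$\Psi(\mathcal V)=\sum_{\mathcal A\subset\mathcal V}\sum_{\mathcal A'\subset\mathcal A}(-1)^{|\mathcal A\setminus\mathcal A'|}\Psi(\mathcal A').$$
Our expression is therefore a signed sum of $O(1)$ terms
$$\sum_{\mathsf R\supset S}\mathbb E\Big[\mathbf 1(S\text{ admissible})\,\mathbf 1(\mathcal A\subset\mathcal V)\,\nabla_S\Phi_{\mathsf R,[\mathcal A']}\Big],\tag{6.5}$$
where $S$ and $\mathcal A'\subset\mathcal A$ are deterministic and $S\cap[\mathcal A']=\emptyset$.

Suppose first that some site $i$ lies outside $S\cup[\mathcal A]$. Then $c_i$ affects neither the indicators nor the graphs $\mathcal G_{S'}$ with $S'\subset S$. It enters only through the factor $W_{t_i}(c_i)$. Sum over the two values of $t_i$ and average over $c_i$. By (6.4), applied to each $\mathcal G_{S'}$, the term (6.5) vanishes.

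Otherwise every site belongs to $S$ or satisfies $\rho_i\le L$. The integrand is zero unless $\omega(\mathcal G_{S'})\ne0$ for some $S'\subset S$. In that case $\mathcal G\in\Omega_{K+1}$, and Lemma 6.1 with the product rule gives
$$|\nabla_S\Phi_{\mathsf R,[\mathcal A']}|\prec\vartheta^{4p}\prod_{i\in S}g_i.$$
By (3.1) and Lemma 3.3, the term (6.5) is
$$\prec\vartheta^{4p}\,\mathbb E\Big[\mathbf 1_{\Omega_{K+1}}\prod_{i=1}^{2p}(\vartheta+\Gamma_i)\Big]\prec\vartheta^{6p}.$$
This proves (6.1), and with it Proposition 4.2. ∎

## Appendix. Identities for the Green's Function

Since $\iota^\top\iota=dI$ and $J^2=I$, we have
$$C^{-1}=\frac{\iota\iota^\top}q-I,\qquad M=\frac{I-uJ}{1-u^2},\qquad Z^{-1}=\frac{\iota\iota^\top}q-M^{-1}.$$
Also,
$$\iota^\top M\iota-qI=\frac{(1+qu^2)I-uA}{1-u^2}=(\kappa R)^{-1}.$$
The Woodbury formula now gives the first identity in (2.3), and shows that $Z$ and $R$ exist simultaneously. The second identity follows from $C\mathbf 1=q\mathbf 1$ and $J\mathbf 1=\mathbf 1$.

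The identities (2.4) are rearrangements of
$$\iota^\top JM\iota=\frac{A-udI}{1-u^2},\qquad\iota^\top M^2\iota=\frac{d(1+u^2)I-2uA}{(1-u^2)^2}.$$
Substituting the first identity of (2.4) into (2.3) gives $\kappa R=I+uA+u^2\iota^\top JZJ\iota$. Its diagonal is (2.5).

Taking the trace of (2.3), with $\operatorname{Tr}M=dN/(1-u^2)$, gives the first identity in (2.6). For the second, sum (2.5) over $x$ and subtract the terms with $a=b$.
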